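\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{df}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Stable anisotropic blow-up for the harmonic map heat flow\\ in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the harmonic map heat flow from $\R^d$, or from any closed Riemannian manifold of dimension $d$, into $S^n$, where $n\in\{3,4\}$ and $d>n$. We prove that an open set of initial maps, which meets every homotopy class, leads to type I blow-up at exactly one point. We determine the asymptotic behavior of these solutions and their blow-up profiles, both of which contain a universal logarithmic correction. No symmetry is assumed.
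\end{abstract}

\section{Introduction}

We consider the harmonic map heat flow into the unit sphere $S^n\subset\R^{n+1}$:
\[
\begin{cases}
 \pa_tu=\Delta_gu+|\nabla u|^2u & \text{in } M\times(0,T),\\
 u(\cdot,0)=u_0 & \text{in } M,
\end{cases}
\tag{H}
\]
where $(M,g)$ is $\R^d$ or a closed Riemannian manifold of dimension $d$. The initial map belongs to the set $\mathcal X$ of smooth maps $M\to S^n$ with bounded derivatives of every order, which we equip with the $C^1$ distance. If the maximal existence time $T$ is finite, then $\|\nabla u(t)\|_\infty\to\infty$ as $t\to T$. The blow-up is of type I if
\[
 \limsup_{t\to T}\sqrt{T-t}\,\|\nabla u(t)\|_\infty<\infty,
\]
and of type II otherwise. The limit $u(x,T)=\lim_{t\to T}u(x,t)$, where it exists, is called the blow-up profile.

For $d\ge3$, blow-up was established by Coron--Ghidaglia \cite{CG} and by Chen--Ding \cite{CD}. The argument of \cite{CD} rests on Struwe's monotonicity formula \cite{St} and applies to open sets of data, but it does not give the rate, the singular set or the shape of the singularity. It is therefore natural to ask which singularities persist under arbitrary small perturbations of $u_0$. We exhibit such a singularity in every dimension $d\ge4$ and describe it up to the blow-up time.

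Most precise results concern corotational maps $\R^n\to S^n$. For $3\le n\le6$, Fan \cite{Fan} found self-similar solutions $u=\Phi(x/\sqrt{T-t})$, where
\begin{equation}\label{Phi-eq}
 \Phi(y)=\Bigl(\sin f(|y|)\frac{y}{|y|},\ \cos f(|y|)\Bigr),\qquad
 f''+\Bigl(\frac{n-1}{r}-\frac r2\Bigr)f'=\frac{n-1}{2r^2}\sin2f .
\end{equation}
Throughout the paper $f$ is an increasing solution with $f(0)=0$ and $\pi/2<f(\infty)\le\pi$ (see Lemma \ref{Fan-lem}). Biernat--Bizo\'n \cite{BB} gave numerical evidence that the first of Fan's solutions governs generic corotational blow-up. Stability under corotational perturbations was proved in \cite{BD,BDS} for $n=3$ and in \cite{AKS} for $4\le n\le6$. Corotational results for other targets are given in \cite{GKS,Wi}. For $n\ge7$ there is no corotational self-similar blow-up \cite{BW}, and the solutions constructed in \cite{BS,GIN} are of type II. Axially symmetric flows into $S^2$ which blow up on a circle were obtained in \cite{DPPW}.

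If $d>n$, then $\Phi(x'/\sqrt{T-t})$ solves (H) on $\R^d=\{(x',x'')\in\R^n\times\R^k\}$, where $k=d-n$. This solution has infinite energy and is singular on a whole $k$-plane. To our knowledge, it has remained open whether it models an isolated or a stable singularity. It has also remained open whether any type I blow-up into a round sphere is stable when $d\ge7$.

We recall what is known about the corresponding question for $\pa_tu=\Delta u+u^p$. The linearization at the constant self-similar solution has the quadratic Hermite polynomials as neutral modes. Their amplitude decays like $|\log(T-t)|^{-1}$, and this produces a logarithm in the blow-up profile (\cite{FK,HV1,HV2,BK}). This behavior is stable \cite{MZ}. Around a nonconstant profile of fewer variables, the analogous neutral mode was analyzed by Harada \cite{Ha} for a nonlinear boundary condition, and by Merle--Rapha\"el--Szeftel \cite{MRS} for the supercritical equation in $\R^4$. Both papers assume axial symmetry, and the solutions of \cite{MRS} form a set of finite codimension. For the mean curvature flow, stability of nondegenerate cylindrical singularities is proved in \cite{SX,CDS}.

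In self-similar variables $Y=(y,z)=x/\sqrt{T-t}$ and $s=-\log(T-t)$, the linearization of (H) at $\Phi(y)$ is
\begin{equation}\label{L-eq}
 \cL w=\Delta w-\frac Y2\cdot\nabla w+|\nabla\Phi|^2w+2(\nabla\Phi:\nabla w)\Phi,\qquad w\cdot\Phi=0,
\end{equation}
where $\nabla v:\nabla w=\sum_i\pa_iv\cdot\pa_iw$. The field $\psi=-\frac12y\cdot\nabla\Phi$ satisfies $\cL\psi=\psi$, so $(|z|^2-2k)\psi$ is a neutral mode. We put
\begin{equation}\label{kappa-eq}
 \kappa=4-n+\frac{\int_{\R^n}|y|^2|\psi|^2e^{-|y|^2/4}dy}{2\int_{\R^n}|\psi|^2e^{-|y|^2/4}dy},
\end{equation}
which is positive for $n\le4$. Our first result shows that this mode governs the blow-up of an open set of solutions.

\begin{thm}\label{1-thm}
Let $n\in\{3,4\}$ and $d=n+k$ with $k\ge1$. There is an open set $\mathcal O\subset\mathcal X$ with the following properties.
\begin{itemize}
\item[\rm(i)] For any $\phi\in\mathcal X$, $p\in M$ and $\delta>0$, there is $u_0\in\mathcal O$ which is homotopic to $\phi$, equals $\phi$ outside $B(p,\delta)$, and satisfies $\|u_0-\phi\|_{H^1}<\delta$.
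\item[\rm(ii)] For every $u_0\in\mathcal O$, the solution of {\rm(H)} blows up at a finite time $T$, and
\[
 \lim_{t\to T}\sqrt{T-t}\,\|\nabla u(t)\|_\infty=\|\nabla\Phi\|_\infty .
\]
\item[\rm(iii)] For every $u_0\in\mathcal O$ there are $p_*\in M$, a linear isometry $\iota_*:\R^d\to T_{p_*}M$, a matrix $\mathsf R_*\in O(n+1)$ and $C>0$ such that $u_*(x,t)=\mathsf R_*u(\exp_{p_*}(\iota_*x),t)$ satisfies
\begin{equation}\label{main-eq}
 \left|u_*\bigl(\sqrt{T-t}\,Y,t\bigr)-\Phi\left(\frac{y}{\sqrt{1+(|z|^2-2k)/(\kappa s)}}\right)\right|
 \le Cs^{-7/4}(1+|Y|)^3
\end{equation}
for all $Y=(y,z)\in\R^n\times\R^k$ and all large $s=-\log(T-t)$.
\end{itemize}
\end{thm}

Our second result shows that the singularity is isolated, although its blow-up limit is singular on a $k$-plane.

\begin{thm}\label{2-thm}
Let $u_0\in\mathcal O$, and let $p_*$ and $u_*$ be as in Theorem {\rm\ref{1-thm}}. Then $u$ extends smoothly to $(M\setminus\{p_*\})\times\{T\}$, and
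\[
 \lim_{x\to0}\left|u_*(x,T)-\Phi\left(\frac{\sqrt{2\kappa|\log|x||}}{|x''|}\,x'\right)\right|=0 .
\]
For $x''=0$, the second term means $\bigl(\sin f(\infty)\,x'/|x'|,\cos f(\infty)\bigr)$.
\end{thm}

\begin{rem}
Thus the flow into $S^3$ has a stable isolated type I singularity on every closed manifold of dimension $d\ge4$. The profile $u(\cdot,T)$ is discontinuous at $p_*$ and has a cusp-shaped core $|x'|\lesssim|x''|/\sqrt{|\log|x''||}$. The restriction $n\le4$ is used only to ensure $\kappa>0$. For $n=5,6$ the proofs apply provided that $\kappa>0$, which we have not verified. We do not claim that $\mathcal O$ is $C^1$-dense in the set of all data which blow up.
\end{rem}

The proof has three steps. First we find all nonnegative modes of $\cL$. The scalar operator $-\Delta+\frac y2\cdot\nabla-|\nabla\Phi|^2$ on $\R^n$ has one negative eigenvalue, so the Morse index of $\Phi$ is at most $n+1$. Translations in space and time already account for $n+1$ unstable directions. This comparison of indices is familiar for harmonic maps from surfaces (see \cite{Ka}), and it needs no numerical information on $f$.

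In the second step we compare the solution with
\[
 \Phi\bigl(y/\sqrt{1+z\cdot Az-2\tr A}\bigr),
\]
where $A$ is a small positive definite matrix. This is a matrix version of the ansatz of \cite{MRS}. We follow the flow for a fixed self-similar time $L$, and then remove the nonnegative modes by changing $A$ and the coordinates, as is done for the mean curvature flow in \cite{SX}. Each step increases $A^{-1}$ by about $\kappa LI$. Gaussian norms give no information where $|z|\sim\sqrt s$, and there we use the cubic weight of \cite{BK}. In one step the linearized flow amplifies the supremum norm by at most $Ce^{L}$, whereas the weight gains $e^{-3L/2}$.

In the last step we follow the scheme of \cite{HV2}. We use \eqref{main-eq} at the time when $|Y|/\sqrt s$ equals a large constant, and show that the solution changes little afterwards.

Section \ref{Pre-sec} contains the linear theory. In Section \ref{Dyn-sec} we state the iteration step, deduce Theorem \ref{1-thm} from it, and compute the motion of the modes. The weighted estimate is proved in Section \ref{Far-sec}, where the iteration step is completed. Theorem \ref{2-thm} is proved in Section \ref{Profile-sec}. The Appendix gives a short construction of $f$.

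\section{Preliminary}\label{Pre-sec}

We write $\br Y=(1+|Y|^2)^{1/2}$, $\rho=e^{-|Y|^2/4}$ and $\Delta_\rho=\Delta-\frac Y2\cdot\nabla$. The inner product and norm of $L^2_\rho=L^2(\rho\,dY)$ are $(\cdot,\cdot)_\rho$ and $\|\cdot\|_\rho$. The same symbols are used on $\R^n$. Matrices carry the operator norm, and
\[
 \|w\|_*=\sup_{Y\in\R^d}\br Y^{-3}\bigl(|w(Y)|+|\nabla w(Y)|\bigr).
\]
We use two standard facts about (H). The first is Bochner's inequality
\begin{equation}\label{Bochner-eq}
 (\pa_t-\Delta_g)|\nabla u|^2\le2|\nabla u|^4+C_M|\nabla u|^2 .
\end{equation}
The second follows from interior parabolic estimates \cite{LSU} at the scale $\sqrt t$. If $|\nabla u|\le\Lambda$ on $M\times[0,t]$ and $t\le1$, then
\begin{equation}\label{second-eq}
 |\nabla^2u(t)|+|\pa_tu(t)|\le C_\Lambda t^{-1/2}.
\end{equation}
If $g$ is replaced by $\lambda^{-2}g$ with $\lambda\le1$, then $C_M$ becomes $C_M\lambda^2$, and $C_\Lambda$ can be taken independent of $\lambda$.

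\subsection{The profile}

The next lemma is essentially due to Fan \cite{Fan}. It is proved in the Appendix.

\begin{lem}\label{Fan-lem}
For $3\le n\le6$, the equation in \eqref{Phi-eq} has a smooth odd solution $f$ such that $f'>0$, $\pi/2<f(\infty)\le\pi$, and $(r\pa_r)^jf=O(r^{-2})$ as $r\to\infty$ for every $j\ge1$.
\end{lem}

The map $\Phi$ is then smooth and solves $\Delta_\rho\Phi+|\nabla\Phi|^2\Phi=0$. For $\theta>0$ put
\[
 U(y,\theta)=\Phi(y/\sqrt\theta),\qquad V=\pa_\theta^2U+|\pa_\theta U|^2U,\qquad\zeta=V(\cdot,1).
\]
Then $-\pa_\theta U=\Delta_yU+|\nabla_yU|^2U$ and $\psi=\pa_\theta U(\cdot,1)$. The field $V$ is the part of $\pa_\theta^2U$ tangent to the sphere. Lemma \ref{Fan-lem} gives
\begin{equation}\label{U-eq}
 |\nabla_yU|\le\frac{C}{(\theta+|y|^2)^{1/2}},\qquad
 |\pa_\theta U|\le\frac{C}{\theta+|y|^2},\qquad
 |\pa_y^\alpha\pa_\theta^jU|\le C_{\alpha,j}\theta^{-j-|\alpha|/2}.
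\end{equation}
Let $A$ be a symmetric $k\times k$ matrix such that $b=\|A\|$ is small and $A\ge\frac b2I$. We set
\[
 \Theta_A(z)=1+z\cdot Az-2\tr A,\qquad\Psi_A(Y)=U(y,\Theta_A(z)).
\]
Since $\Theta_A\ge\frac12(1+b|z|^2)$ and $|\nabla\Theta_A|^2\le4b\Theta_A$, it follows from \eqref{U-eq} that
\begin{equation}\label{Psi-eq}
\begin{gathered}
 |\nabla\Psi_A|\le C(1+|y|^2+b|z|^2)^{-1/2},\qquad|\nabla_z\Psi_A|\le Cb^{1/2},\qquad|\nabla^2\Psi_A|\le C,\\
 |\Psi_A-\Phi|+|\nabla(\Psi_A-\Phi)|+|V(y,\Theta_A)-\zeta|\le Cb\br Y^2 .
\end{gathered}
\end{equation}

\subsection{Linear operator $\cL$}

We call $w$ tangent if $w\cdot\Phi=0$. Let $\cL_0$ be the operator \eqref{L-eq} in the variable $y$ alone. It maps tangent fields to tangent fields, as one sees by expanding $\Delta_\rho(w\cdot\Phi)=0$. We realize $-\cL_0$ as the self-adjoint operator associated with the restriction to tangent fields of the form
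\[
 Q(w)=\int_{\R^n}\bigl(|\nabla w|^2-|\nabla\Phi|^2|w|^2\bigr)\rho\,dy,\qquad w\in H^1_\rho(\R^n;\R^{n+1}).
\]
Its spectrum is discrete, because $H^1_\rho$ embeds compactly in $L^2_\rho$.

\begin{lem}\label{spec-lem}
The nonnegative eigenvalues of $\cL_0$ are $1$, $\frac12$ and $0$. The corresponding eigenspaces are
\[
 \R\psi,\qquad\operatorname{span}\{\pa_1\Phi,\dots,\pa_n\Phi\},\qquad\{\Omega\Phi;\ \Omega^T=-\Omega\}.
\]
\end{lem}

\begin{proof}
These fields are eigenfunctions with the stated eigenvalues, since (H) on $\R^n$ is invariant under time translations, space translations and rotations of $S^n$.

Consider the scalar operator $\mathcal S=-\Delta_\rho-|\nabla\Phi|^2$ and decompose it in spherical harmonics of degree $\ell$. Every component of $\Phi$ lies in its kernel. For $\ell=0$, the zero mode $\cos f$ has exactly one zero. By the Sturm oscillation theorem, $0$ is the second eigenvalue of this sector and is simple. For $\ell=1$, the zero mode $\sin f$ is positive, so $0$ is the first eigenvalue. For $\ell\ge2$ the centrifugal term is strictly larger than for $\ell=1$, so all eigenvalues are positive. Hence $\mathcal S$ has exactly one negative eigenvalue, and its kernel is spanned by the components of $\Phi$. On the whole space $H^1_\rho(\R^n;\R^{n+1})$, the form $Q$ therefore has index $n+1$. Its null space consists of the fields $\Omega\Phi$, where $\Omega$ is an arbitrary matrix.

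Let $\mathcal E=\operatorname{span}\{\psi,\pa_1\Phi,\dots,\pa_n\Phi\}$. This space has dimension $n+1$ because $f'(0)>0$, and $Q$ is negative definite on it. Thus $H^1_\rho=\mathcal E\oplus\mathcal E'$, where $\mathcal E'$ is the $Q$-orthogonal complement, and $Q\ge0$ on $\mathcal E'$.

Let $w$ be a tangent field which is orthogonal to $\mathcal E$ in $L^2_\rho$. Since $\cL_0\mathcal E=\mathcal E$, we have $w\in\mathcal E'$, and so $Q(w)\ge0$. If $Q(w)=0$, the Cauchy--Schwarz inequality on $\mathcal E'$ shows that $w$ is $Q$-orthogonal to $\mathcal E'$ as well as to $\mathcal E$. Then $w=\Omega\Phi$ with $\Phi\cdot\Omega\Phi=0$. The image of $\Phi$ contains an open subset of $S^n$, so $\Omega$ is skew.
\end{proof}

On tangent fields over $\R^d$ we have $\cL=\cL_0+\Delta_z-\frac z2\cdot\nabla_z$. Hermite polynomials of degree $m$ in $z$ contribute the eigenvalue $-m/2$. Hence $\cL\le1$, and the sum $\mathcal N$ of the eigenspaces with nonnegative eigenvalues consists of the fields
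\begin{equation}\label{modes-eq}
 \bigl(a+\xi\cdot z+z\cdot Gz-2\tr G\bigr)\psi+(\eta+Hz)\cdot\nabla_y\Phi+\Omega\Phi .
\end{equation}
Here $a\in\R$, $\xi\in\R^k$, $\eta\in\R^n$, $H$ is an $n\times k$ matrix, $G$ is symmetric and $\Omega$ is skew. These coefficients are unique, and the term containing $G$ lies in the kernel of $\cL$. Let $\Pi$ be the orthogonal projection of $L^2_\rho(\R^d;\R^{n+1})$ onto $\mathcal N$, and let $G[w]$ be the coefficient $G$ of $\Pi w$. There is $\gamma>0$ such that every tangent $w$ satisfies
\begin{equation}\label{gap-eq}
 \|(1-\Pi)e^{s\cL}w\|_\rho\le e^{-\gamma s}\|w\|_\rho .
\end{equation}

\begin{lem}\label{zeta-lem}
For every symmetric matrix $A$, we have $\Pi(4|Az|^2\zeta)=-\kappa(z\cdot A^2z)\psi$.
\end{lem}

\begin{proof}
Put $r=|y|$, $\mathbf e=(\cos f\;y/r,-\sin f)$ and $h=-\frac12rf'$. Since $\pa_\theta[f(r/\sqrt\theta)]=\theta^{-1}h(r/\sqrt\theta)$, we have
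\[
 \psi=h\mathbf e,\qquad\zeta=-\Bigl(h+\frac r2h'\Bigr)\mathbf e .
\]
For skew $\Omega$, the functions $\mathbf e\cdot\pa_i\Phi$ and $\mathbf e\cdot\Omega\Phi$ are odd in $y$. Hence $\zeta$ is orthogonal to $\pa_i\Phi$ and $\Omega\Phi$ in $L^2_\rho(\R^n)$. An integration by parts gives
\[
 (\zeta,\psi)_\rho=-\int_{\R^n}\Bigl(h^2+\frac14y\cdot\nabla h^2\Bigr)\rho\,dy
 =-\int_{\R^n}\Bigl(1-\frac n4+\frac{|y|^2}8\Bigr)h^2\rho\,dy=-\frac\kappa4\|\psi\|_\rho^2 .
\]
Since $|Az|^2\psi\in\mathcal N$, the claim follows.
\end{proof}

\subsection{Linearized heat flow}

\begin{lem}\label{sup-lem}
There is $C_0\ge2$ with the following property. Let $\alpha\ge0$, $\tau\in[\frac12,1)$ and $U_\alpha(x,t)=U(x',1+\alpha-t)$. Let $w$ be continuous and bounded on $\R^d\times[0,\tau]$, with bounded gradient, and suppose that for $t>0$
\begin{equation}\label{lin-eq}
 \pa_tw=\Delta w+|\nabla U_\alpha|^2w+2(\nabla U_\alpha:\nabla w)U_\alpha,\qquad w\cdot U_\alpha=0 .
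\end{equation}
If $|w(\cdot,0)|\le1$, then
\[
 |w(\cdot,\tau)|+\sqrt{1-\tau}\,|\nabla w(\cdot,\tau)|\le\frac{C_0}{1-\tau}.
\]
\end{lem}

\begin{proof}
In the variables $Y=x/\sqrt{1+\alpha-t}$ and $s=\log\frac{1+\alpha}{1+\alpha-t}$, the equation becomes $\pa_sw=\cL w$. Since $\cL\le1$, we have $\|w(s)\|_\rho\le Ce^s$. Since $w$ is tangent,
\begin{equation}\label{Kato-eq}
 (\pa_s-\Delta_\rho)|w|^2\le2|\nabla\Phi|^2|w|^2 .
\end{equation}
The maximum principle gives $|w|\le C$ for $s\le1$. Fix $r_0$ such that $|\nabla\Phi|\le1$ for $|y|\ge r_0$. For $s\ge1$, interior estimates and the $L^2_\rho$ bound yield $|w(y,0,s)|\le Ce^s$ for $|y|\le r_0$. For any $z_0$, the field $w(y,z+e^{s/2}z_0,s)$ satisfies the same hypotheses. Hence $|w|\le Ce^s$ on the whole cylinder $|y|\le r_0$. Outside it, $e^{-2s}|w|^2$ is a bounded subsolution of $\pa_s-\Delta_\rho$ by \eqref{Kato-eq}. Therefore
\[
 |w|\le Ce^s\le\frac{C}{1-t}
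\]
everywhere, with $C$ independent of $\alpha$ and $\tau$. Finally $|\nabla U_\alpha|\le C(1-\tau)^{-1/2}$ for $t\le\tau$. The gradient bound then follows from interior estimates on backward parabolic cylinders of radius $\sqrt{1-\tau}$.
\end{proof}

\section{Dynamics of the neutral modes}\label{Dyn-sec}

We fix constants $K$ and $L$ such that
\begin{equation}\label{KL-eq}
 K=16\gamma^{-1}\bigl\||z|^2\zeta\bigr\|_\rho,\qquad e^{-\gamma L}\le\frac14,\qquad\kappa L\ge15,\qquad e^{L/2}>4C_0,
\end{equation}
and put $\tau=1-e^{-L}$. Unless stated otherwise, $C$ and the constants in $O(\cdot)$ depend only on $M$, $\Phi$ and $L$. Let $\chi:\R\to[0,1]$ be smooth, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. We set $\chi_b(Y)=\chi(b|Y|)$.

A \emph{frame} is a quadruple $F=(p,\iota,\lambda,\mathsf R)$, where $p\in M$, $\iota:\R^d\to T_pM$ is a linear isometry, $\lambda>0$ and $\mathsf R\in O(n+1)$. For $\phi\in\mathcal X$ and $\sigma\ge0$ we write
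\[
 \phi^F(Y)=\mathsf R\,\phi\bigl(\exp_p(\lambda\iota Y)\bigr),\qquad F_\sigma=(p,\iota,e^{-\sigma/2}\lambda,\mathsf R).
\]
Changes of frame are almost affine. Indeed, let $|Y_0|\le1$, $\mu\in[\frac12,2]$ and $\mathsf S\in O(d)$. Put $p'=\exp_p(\lambda\iota Y_0)$ and $\lambda'=\mu\lambda$, and let $\iota'$ be the parallel transport of $\iota\mathsf S$ to $p'$ along this geodesic. As long as $\lambda\br Y$ is small, we have $\exp_{p'}(\lambda'\iota'Y)=\exp_p(\lambda\iota\,\mathcal T(Y))$, where Taylor's formula gives
\begin{equation}\label{chart-eq}
 \mathcal T(Y)=Y_0+\mu\mathsf SY+O(\lambda\br Y^2),\qquad\nabla\mathcal T(Y)=\mu\mathsf S+O(\lambda\br Y).
\end{equation}

\begin{df}\label{adm-df}
Let $\phi\in\mathcal X$, let $F$ be a frame and let $A$ be a positive definite symmetric matrix. Put $b=\|A\|$ and $\ep_0=\chi_b(\phi^F-\Psi_A)$. We call $\ep_0$ the remainder, and we say that $(\phi,F,A)$ is admissible if
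\begin{itemize}
\item[\rm(a)] $A\ge\frac b2I$ and $\lambda\le b^4$;
\item[\rm(b)] $\|\ep_0\|_\rho\le Kb^2$ and $\|G[\ep_0]\|\le b^2$;
\item[\rm(c)] $\|\ep_0\|_*\le b^{7/4}$;
\item[\rm(d)] $\lambda|\nabla\phi|\le b^{1/20}$ on $M\setminus B(p,\lambda b^{-9/16})$.
\end{itemize}
\end{df}

The following proposition is the iteration step.

\begin{pro}\label{step-pro}
There is $b_0>0$ such that the following holds. Let $(u_0,F,A)$ be admissible with $b\le b_0$, and put $\omega=\|\Pi\ep_0\|_\rho+b^{11/4}$. Then the solution of {\rm(H)} exists on $[0,\tau\lambda^2]$. There is an admissible triple $(u(\tau\lambda^2),F',A')$, with $b'=\|A'\|<b$ and remainder $\ep_0'$, such that
\begin{gather}
 \|(A')^{-1}-A^{-1}-\kappa LI\|\le\min\{5,C\omega b^{-2}\},\qquad\|\Pi\ep_0'\|_\rho\le Cb^{11/4},\label{stepA-eq}\\
 |e^{L/2}\lambda'/\lambda-1|\le Cb^2,\qquad\dist(p',p)\le C\lambda\omega/b,\qquad\dist(\iota',\iota)+\|\mathsf R'-\mathsf R\|\le C\omega .\label{stepF-eq}
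\end{gather}
Here $\dist(\iota',\iota)$ is the distance in the orthonormal frame bundle. Moreover, for $\sigma\in[0,L]$ and $t=(1-e^{-\sigma})\lambda^2$,
\begin{equation}\label{between-eq}
\begin{gathered}
 |u(t)^{F_\sigma}-\Psi_A|\le Cb^{7/4}\br Y^3,\qquad|\nabla(u(t)^{F_\sigma}-\Psi_A)|\le Cb^{1/20}\qquad\text{for }|Y|\le1/b,\\
 \lambda|\nabla u(t)|\le2b^{1/20}\qquad\text{on }M\setminus B(p,\lambda b^{-9/16}).
\end{gathered}
\end{equation}
\end{pro}

\begin{proof}[\bf Proof of Theorem \ref{1-thm}]
Let $\mathcal O$ be the interior of the set of maps which belong to an admissible triple with $b\le b_0$.

We first prove (i). In normal coordinates at $p$, compose $\phi$ with $x\mapsto(1-\chi(|x|/r))x$. This preserves the homotopy class and changes $\phi$ by $O(r^{d/2})$ in $H^1$. So we may assume that $\phi$ is constant near $p$. Choose $\mathsf R$ which sends this constant to the pole $(0,\dots,0,1)$, and let ${\rm Exp}$ be the exponential map of $S^n$ at the pole. Take $A=bI$ and $F=(p,\iota,b^4,\mathsf R)$, with any $\iota$ and with $b$ small. Then $\Psi_A={\rm Exp}(Z)$, where $Z=f(|y|/\sqrt{\Theta_A})\,y/|y|$. Define $u_0$ by
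\[
 u_0^F={\rm Exp}(\chi_{b/2}Z)\quad\text{for }|Y|\le4/b,\qquad u_0=\phi\quad\text{outside }B(p,4b^3).
\]
This map is smooth and homotopic to $\phi$, and its remainder vanishes. As in \eqref{Psi-eq}, we have $|\nabla Z|\le C(1+b|Y|^2)^{-1/2}$. Hence $\lambda|\nabla u_0|=O(b^{1/16})$ outside $B(p,\lambda b^{-9/16})$. Conditions (b)--(d) therefore hold with strict inequalities, and they persist on a $C^1$ neighborhood of $u_0$. Thus $u_0\in\mathcal O$. Also $\|u_0-\phi\|_{H^1}^2\le C\lambda^{d-2}b^{-d}=Cb^{3d-8}$, which is small.

Now let $u_0\in\mathcal O$. In the rest of this proof, constants may depend on $u_0$. Iterating Proposition \ref{step-pro}, we obtain admissible triples $(u(t_j),F^j,A_j)$, where $F^j=(p_j,\iota_j,\lambda_j,\mathsf R_j)$, $t_0=0$ and $t_{j+1}=t_j+\tau\lambda_j^2$. By \eqref{stepA-eq} and $\kappa L\ge15$, the norm $b_j$ is comparable to $1/j$, and $\omega_j=O(j^{-11/4})$. Summing \eqref{stepA-eq} gives
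\begin{equation}\label{Aj-eq}
 A_j^{-1}=\kappa Lj\,I+O(j^{1/4}).
\end{equation}
By \eqref{stepF-eq}, $\lambda_{j+1}^2=e^{-L}\lambda_j^2(1+O(j^{-2}))$. Hence $t_j$ increases to a finite limit $T$, and
\[
 T-t_j=\lambda_j^2(1+O(j^{-2})),\qquad-\log\lambda_j^2=Lj+O(1).
\]
Moreover $(p_j,\iota_j,\mathsf R_j)$ converges to some $(p_*,\iota_*,\mathsf R_*)$, with
\[
 \lambda_j^{-1}\dist(p_j,p_*)+\dist(\iota_j,\iota_*)+\|\mathsf R_j-\mathsf R_*\|=O(j^{-7/4}).
\]

Let $t=t_j+(1-e^{-\sigma})\lambda_j^2$ with $\sigma\in[0,L]$. Then $T-t=e^{-\sigma}\lambda_j^2(1+O(j^{-2}))$ and $s=Lj+O(1)$. By \eqref{Psi-eq} and the definition of $\Psi_A$, the supremum of $|\nabla\Psi_{A_j}|$ over $|Y|\le1/b_j$ tends to $\|\nabla\Phi\|_\infty$. So \eqref{between-eq} gives (ii).

The estimate \eqref{main-eq} is trivial for $|Y|\ge s^{7/12}$. For smaller $|Y|$, we pass from the frame $(p_*,\iota_*,\sqrt{T-t},\mathsf R_*)$ to $F^j_\sigma$. By \eqref{chart-eq}, the transition map is $Y+O(s^{-7/4}\br Y)$. Since $\nabla\Psi_{A_j}$ is bounded, \eqref{between-eq} yields
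\[
 |u_*(\sqrt{T-t}\,Y,t)-\Psi_{A_j}(Y)|\le Cs^{-7/4}\br Y^3 .
\]
Finally $A_j=(\kappa s)^{-1}I+O(s^{-7/4})$ by \eqref{Aj-eq}. Replacing $A_j$ by $(\kappa s)^{-1}I$ changes $\Psi_{A_j}$ by $O(s^{-7/4}\br Y^2)$. This proves (iii).
\end{proof}

We begin the proof of Proposition \ref{step-pro} with two lemmas. Until the end of Section \ref{Far-sec}, the triple $(u_0,F,A)$ is admissible and $b$ is sufficiently small. We replace $g$, $t$ and $u$ by $\lambda^{-2}g$, $\lambda^{-2}t$ and $\mathsf Ru$. We use the normal coordinates $x=(x',x'')$ given by $\iota$ on the ball $|x|\le4/b$. Since $\lambda\le b^4$, the metric coefficients on this ball differ from the Euclidean ones by $O(b^6)$ in $C^1$. For $t\le\tau$ we put
\[
 \Psi(x,t)=\Psi_A\Bigl(\frac{x}{\sqrt{1-t}}\Bigr)=U(x',\Theta),\qquad\Theta=(1-2\tr A)(1-t)+x''\cdot Ax''.
\]
Since $\pa_t\Theta-\Delta\Theta=-1$, the equation for $U$ gives the exact identity
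\begin{equation}\label{residual-eq}
 \pa_t\Psi-\Delta\Psi-|\nabla\Psi|^2\Psi=-4|Ax''|^2V(x',\Theta).
\end{equation}
We define on all of $\R^d$
\[
 v(x,t)=\chi_b(x)\bigl(u(x,t)-\Psi(x,t)\bigr),\qquad\ep(Y,s)=v(e^{-s/2}Y,1-e^{-s}).
\]
Thus $v(0)=\ep(0)=\ep_0$.

\begin{lem}\label{apriori-lem}
The solution exists on $[0,\tau]$. On this interval,
\begin{gather}
 \|v(t)\|_*\le Cb^{7/4},\qquad\|\nabla v(t)\|_\infty\le Cb^{1/20},\label{apriori-eq}\\
 |\nabla u|\le2b^{1/20}\qquad\text{on }\mathcal D=M\setminus B\bigl(p,\tfrac12e^{-L/2}b^{-9/16}\bigr).\label{exterior-eq}
\end{gather}
Furthermore
\begin{equation}\label{v-eq}
 \pa_tv-\Delta v=|\nabla\Psi+\nabla v|^2v+\bigl((2\nabla\Psi+\nabla v):\nabla v\bigr)\Psi+4|Ax''|^2V(x',\Theta)+E,
\end{equation}
where $|E|\le Cb^3t^{-1/2}\br x^3$.
\end{lem}

\begin{proof}
By \eqref{Psi-eq} we can fix $\Lambda$, independent of $A$, such that $|\nabla\Psi|\le\frac\Lambda2-1$ for $t\le\tau$. Note that
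\begin{equation}\label{weight-eq}
 b^{7/4}\br x^3\le Cb^{1/16}\qquad\text{for }|x|\le b^{-9/16}.
\end{equation}
Hence (c) and (d) give $|\nabla u_0|\le\Lambda/2$. Suppose that $|\nabla u|\le\Lambda$ on $M\times[0,\tau^*]$ for some $\tau^*\le\tau$. We prove all the estimates on $[0,\tau^*]$, together with $|\nabla u|\le\Lambda/2$. The lemma then follows by continuation.

Put $\tilde u=\Psi+v$ and $E=\pa_t\tilde u-\Delta\tilde u-|\nabla\tilde u|^2\tilde u$. Subtracting \eqref{residual-eq} gives \eqref{v-eq}. For $|x|\le1/b$ we have $\tilde u=u$, so $E$ comes only from the metric, and $|E|\le Cb^6t^{-1/2}$ by \eqref{second-eq}. For $|x|\ge1/b$, each term of $E$ is $O(t^{-1/2})$, and $1\le b^3\br x^3$. This proves the bound on $E$.

We regard \eqref{v-eq} as a linear system for $v$ with bounded coefficients. Its source is bounded by $Cb^2t^{-1/2}\br x^3$. For $0<t\le1$, the heat semigroup satisfies
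\[
 \|e^{t\Delta}w\|_*\le C\|w\|_*,\qquad\|e^{t\Delta}w\|_*\le Ct^{-1/2}\sup_x\br x^{-3}|w(x)| .
\]
Duhamel's formula and (c) give
\[
 \|v(t)\|_*\le Cb^{7/4}+C\int_0^t(t-t')^{-1/2}\|v(t')\|_*\,dt'.
\]
Gronwall's inequality for this weakly singular kernel yields $\|v(t)\|_*\le Cb^{7/4}$.

By \eqref{weight-eq}, we have $|\nabla v|\le Cb^{1/16}$ for $|x|\le b^{-9/16}$. In particular $|\nabla u|\le\Lambda/2$ on this ball. On its intersection with $\mathcal D$, \eqref{Psi-eq} gives $|\nabla\Psi|\le Cb^{1/16}$, and so $|\nabla u|\le b^{1/20}$. Together with (d), this shows that $|\nabla u|^2\le b^{1/10}$ on the parabolic boundary of $\mathcal D\times[0,\tau^*]$. We apply the maximum principle to \eqref{Bochner-eq} twice. The bound $|\nabla u|\le\Lambda$ first gives $|\nabla u|^2\le Cb^{1/10}$ in $\mathcal D$. Then $2|\nabla u|^2+C_M\lambda^2\le1$ there, and we obtain $|\nabla u|^2\le e^tb^{1/10}$. This proves \eqref{exterior-eq} and $|\nabla u|\le\Lambda/2$ on $M$.

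Finally, for $b^{-9/16}\le|x|\le2/b$ we have $|\nabla v|\le C(|\nabla u|+|\nabla\Psi|+b)\le Cb^{1/20}$. This completes \eqref{apriori-eq}.
\end{proof}

\begin{lem}\label{Gauss-lem}
We have
\[
 \|(1-\Pi)\ep(L)\|_\rho\le\frac K2b^2+Cb^{11/4}.
\]
The coefficients of $\Pi\ep(L)$ in \eqref{modes-eq} satisfy
\[
 G=G[\ep_0]-\kappa LA^2+O(b^{11/4}),\qquad|a|\le Cb^2,\qquad|\xi|+|\eta|+\|H\|+\|\Omega\|\le C\omega .
\]
In particular, since $\omega\le Cb^2$, we have $\|\ep(L)\|_\rho\le Cb^2$.
\end{lem}

\begin{proof}
We write \eqref{v-eq} in the variables $(Y,s)$ and use \eqref{Psi-eq} and \eqref{apriori-eq}. For $0<s\le L$ this gives
\begin{equation}\label{ep-eq}
 \pa_s\ep=\cL\ep+4|Az|^2\zeta+O\bigl(b^{11/4}s^{-1/2}\br Y^6\bigr),
\end{equation}
where the expression \eqref{L-eq} is applied to a field which need not be tangent. Put $\nu=\ep\cdot\Phi$ and $\ep^\top=\ep-\nu\Phi$. For $|Y|\le1/b$, both $\Psi_A$ and $\Psi_A+\ep$ have length one, so
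\[
 \nu=\ep\cdot(\Phi-\Psi_A)-\tfrac12|\ep|^2 .
\]
Hence $|\nu|+|\nabla\nu|\le Cb^{11/4}\br Y^6$ there. For $|Y|\ge1/b$, the same bound follows directly from \eqref{apriori-eq}. The tangent part of $\cL(\nu\Phi)$ is $2\sum_i\pa_i\nu\,\pa_i\Phi$. Thus \eqref{ep-eq} also holds with $\ep^\top$ in place of $\ep$. By Duhamel's formula,
\[
 \ep(L)=e^{L\cL}\ep^\top(0)+\int_0^Le^{s\cL}\bigl(4|Az|^2\zeta\bigr)ds+O(b^{11/4})\qquad\text{in }L^2_\rho .
\]
By \eqref{gap-eq}, \eqref{KL-eq} and (b), each of the first two terms contributes at most $Kb^2/4$ to $\|(1-\Pi)\ep(L)\|_\rho$. Moreover $\Pi\ep^\top(0)=\Pi\ep_0$, and Lemma \ref{zeta-lem} gives
\[
 \Pi e^{s\cL}\bigl(4|Az|^2\zeta\bigr)=-\kappa\bigl(z\cdot A^2z-2\tr A^2\bigr)\psi-2\kappa e^s(\tr A^2)\psi .
\]
The estimates for the coefficients follow.
\end{proof}

\section{Estimate far from the origin}\label{Far-sec}

The constant in \eqref{apriori-eq} may be large, so that estimate cannot be iterated. We now improve it at the end of the time interval.

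\begin{lem}\label{contract-lem}
If $b$ is small enough, then $\|\ep(L)\|_*\le\frac14b^{7/4}$.
\end{lem}

\begin{proof}
Otherwise there are admissible triples with $b_j\to0$ and points $Y_j$ such that
\[
 |\ep_j(Y_j,L)|+|\nabla\ep_j(Y_j,L)|>\tfrac14b_j^{7/4}\br{Y_j}^3 .
\]
Put
\[
 x_j=e^{-L/2}Y_j,\qquad N_j=b_j^{7/4}\br{x_j}^3,\qquad w_j(x,t)=N_j^{-1}v_j(x+x_j,t).
\]
Then
\begin{equation}\label{contra-eq}
 |w_j(0,\tau)|+\sqrt{1-\tau}\,|\nabla w_j(0,\tau)|>\frac{\br{Y_j}^3}{4\br{x_j}^3}\ge\frac14 .
\end{equation}
By \eqref{apriori-eq},
\begin{equation}\label{wj-eq}
 |w_j|+|\nabla w_j|\le C\bigl(1+|x|/\br{x_j}\bigr)^3,
\end{equation}
and by (c) this holds with $C=1$ at $t=0$. By \eqref{v-eq}, $w_j$ solves a linear system with uniformly bounded coefficients and with a source bounded by $Cb_j^{1/4}t^{-1/2}(1+|x|)^3$. We use interior $L^p$ estimates and the Arzel\`a--Ascoli theorem to pass to a subsequence. Then $w_j\to w$ and $\nabla w_j\to\nabla w$ locally uniformly on $\R^d\times(0,\tau]$, and $w_j(\cdot,0)$ converges locally uniformly. Duhamel's formula and \eqref{wj-eq} show that $w$ attains this limiting initial value continuously.

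Suppose first that $x_j$ is bounded along a subsequence. By Lemma \ref{Gauss-lem}, $w_j(\cdot,\tau)=O(b_j^{1/4})$ in $L^2_{\rm loc}$. Hence $w(\cdot,\tau)=0$, which contradicts \eqref{contra-eq}.

Therefore $|x_j|\to\infty$. By \eqref{wj-eq}, $w$ and $\nabla w$ are bounded, $|w(\cdot,0)|\le1$, and $w(\cdot,0)$ has Lipschitz constant at most one. By \eqref{contra-eq} and \eqref{KL-eq},
\begin{equation}\label{large-eq}
 |w(0,\tau)|+\sqrt{1-\tau}\,|\nabla w(0,\tau)|\ge\tfrac14e^{3L/2}>C_0e^L .
\end{equation}
Recall from \eqref{apriori-eq} that $\nabla v_j\to0$ uniformly. Along a further subsequence, one of two cases occurs.

In the first case, $|x_j'|^2+x_j''\cdot A_jx_j''\to\infty$. By \eqref{Psi-eq}, $\nabla\Psi_j(\cdot+x_j,\cdot)\to0$ locally uniformly. So $w$ is a bounded solution of the heat equation, and $|w|+|\nabla w|\le2$. This contradicts \eqref{large-eq}.

In the second case, $x_j'\to x_\infty'$ and $x_j''\cdot A_jx_j''\to\alpha\in[0,\infty)$. Then $A_jx_j''\to0$, and so
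\[
 \Psi_j(x+x_j,t)\to U(x'+x_\infty',1+\alpha-t)
\]
locally uniformly, together with the gradients. Moreover $|x_j|=O(b_j^{-1/2})$. Thus $N_j\to0$, and $\chi_{b_j}(\cdot+x_j)=1$ on any fixed ball for large $j$. On such a ball,
\[
 w_j\cdot\Psi_j(\cdot+x_j,\cdot)=-\tfrac12N_j|w_j|^2\to0 .
\]
Up to a translation in $x'$, the limit $w$ therefore satisfies \eqref{lin-eq}. Lemma \ref{sup-lem} now contradicts \eqref{large-eq}.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{step-pro}]
Lemma \ref{apriori-lem} gives the existence of the solution and \eqref{between-eq}. Let $a,\xi,\eta,G,H,\Omega$ be the coefficients of $\Pi\ep(L)$. By Lemma \ref{Gauss-lem}, they are all $O(b^2)$.

We put $A'=A+G$. Then $b'=b(1+O(b))$, and
\[
 (A')^{-1}=A^{-1}-A^{-1}GA^{-1}+O(b)=A^{-1}+\kappa LI-A^{-1}G[\ep_0]A^{-1}+O(b^{3/4}).
\]
Since $\|A^{-1}\|\le2/b$ and $\|G[\ep_0]\|\le\min\{b^2,C\omega\}$, we obtain the first estimate in \eqref{stepA-eq}. The eigenvalues of $(A')^{-1}$ thus lie in
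\[
 \bigl[\,b^{-1}+\kappa L-5,\ 2b^{-1}+\kappa L+5\,\bigr].
\]
As $\kappa L\ge15$, the right endpoint is at most twice the left one. Hence $b'<b$ and $A'\ge\frac{b'}2I$.

We define $F'$ by applying to $F_L$ the change of frame described before \eqref{chart-eq}, with
\[
 Y_0=\bigl(-\eta,-\tfrac12A^{-1}\xi\bigr),\qquad\mu=1+\frac a2,\qquad\mathsf S=e^\Sigma,\qquad\Sigma(y,z)=(-Hz,H^Ty),
\]
and with $\mathsf R'=e^{-\Omega}\mathsf R$. Since $|Y_0|\le C\omega/b\le Cb$, the estimates \eqref{stepF-eq} hold. Since $e^{L/2}>8$, we have $\lambda'\le\lambda/4\le(b')^4$, which completes (a). The ball $B(p',\lambda'(b')^{-9/16})$ of the original metric contains $M\setminus\mathcal D$. So \eqref{exterior-eq} and $\lambda'\le\lambda/4$ give (d).

It remains to estimate the new remainder. Let $\mathcal T(Y)=(\tilde y,\tilde z)$ be the transition map from $F'$ to $F_L$. For $|Y|\le2/b'$, \eqref{chart-eq} gives $\nabla\mathcal T=I+O(b^2)$ and
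\[
 \tilde y=y+\frac a2y-\eta-Hz+O(b^3\br Y),\qquad\tilde z=z-\frac12A^{-1}\xi+O(b^2\br Y).
\]
In particular $|\mathcal T(Y)|\le3/b<e^{L/2}/b$, so the cutoff in the definition of $\ep(L)$ equals one at $\mathcal T(Y)$. Therefore
\begin{equation}\label{new-eq}
 \ep_0'=\chi_{b'}\bigl(e^{-\Omega}\ep(L)\circ\mathcal T+J\bigr),\qquad J=e^{-\Omega}U(\tilde y,\Theta_A(\tilde z))-U(y,\Theta_{A'}(z)).
\end{equation}
We have
\[
 \Theta_A(\tilde z)-\Theta_{A'}(z)=-\xi\cdot z-(z\cdot Gz-2\tr G)+O(b^3\br Y^2),
\]
and the gradient of the left side is $O(b^2\br Y)$. All derivatives of $U$ are bounded on the convex set $\{\theta\ge\frac12\}$. We expand $U$ at $(y,\Theta_{A'}(z))$, and use $\Theta_{A'}=1+O(b\br Y^2)$ and $\frac12y\cdot\nabla\Phi=-\psi$. For $|Y|\le2/b'$ this yields
\begin{equation}\label{J-eq}
 |J|+|\nabla J|\le Cb^2\br Y^2,\qquad J=-\Pi\ep(L)+O(b^3\br Y^4).
\end{equation}
From \eqref{new-eq}, \eqref{J-eq} and Lemma \ref{contract-lem},
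\[
 \|\ep_0'\|_*\le(1+Cb)\tfrac14b^{7/4}+Cb^2\le(b')^{7/4},
\]
which is (c). Next, $|\mathcal T(Y)-Y|\le Cb\br Y$, and so
\[
 e^{-\Omega}\ep(L)\circ\mathcal T-\ep(L)=O(b^{11/4}\br Y^4).
\]
Since $1-\chi_{b'}\le Cb^3\br Y^3$, we conclude that
\[
 \ep_0'=(1-\Pi)\ep(L)+O(b^{11/4})\qquad\text{in }L^2_\rho .
\]
This proves the second estimate in \eqref{stepA-eq}. Together with Lemma \ref{Gauss-lem}, it also proves (b).
\end{proof}

\section{Singularity of the blow-up profile}\label{Profile-sec}

We return to the original metric and fix $u_0\in\mathcal O$. Constants may now depend on $u_0$. Apply \eqref{between-eq} and \eqref{Psi-eq} on each interval $[t_j,t_{j+1}]$, and recall that $b_j$ is comparable to $1/s$ and that $\dist(p_j,p_*)=o(\lambda_j)$. For $t$ close to $T$ and all $q\in M$, we obtain
\begin{equation}\label{grad-eq}
 \sqrt{T-t}\,|\nabla u(q,t)|\le C\Bigl(1+\frac{\dist(q,p_*)^2}{(T-t)s}\Bigr)^{-1/2}+Cs^{-1/20}.
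\end{equation}
We combine this with a nondegeneracy lemma of the type introduced by Giga--Kohn \cite{GK}.

\begin{lem}\label{reg-lem}
There are $r_1,C>0$, depending only on $M$, with the following property. Let $r\le r_1$ and $\delta\le\frac14$. Suppose that
\[
 \sqrt{T-t}\,|\nabla u|\le\delta\qquad\text{on }B(q,2r)\times[T-r^2,T).
\]
Then $u$ extends smoothly to $B(q,r)\times\{T\}$, and $|u(q,T)-u(q,T-r^2)|\le C\delta$.
\end{lem}

\begin{proof}
Rescale so that $r=1$. If $r_1$ is small, then $C_M\le\frac18$ in \eqref{Bochner-eq}. Take a cutoff function $\vartheta$ supported in $B(q,2)$ which equals a fixed small constant $\vartheta_0>0$ on $B(q,1)$, such that
\[
 0\le\vartheta\le1,\qquad|\Delta_g\vartheta^2|+8|\nabla\vartheta|^2\le\tfrac12 .
\]
Put $D=T-t+\vartheta^2\le2$ and $W=2\delta^2/D$. Then
\[
 (\pa_t-\Delta_g)W=\frac{2\delta^2}{D^2}\Bigl(1+\Delta_g\vartheta^2-\frac{8\vartheta^2|\nabla\vartheta|^2}{D}\Bigr)\ge\frac{\delta^2}{D^2}\ge2W^2+C_MW .
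\]
We have $|\nabla u|^2\le W$ on the parabolic boundary of $B(q,2)\times[T-1,T)$. By comparison, $|\nabla u|\le\sqrt2\,\delta/\vartheta_0$ on $B(q,1)\times[T-1,T)$. Parabolic regularity gives the smooth extension.

Let $\beta\ge0$ be a smooth function supported in $B(q,1)$, with integral one and $|\nabla\beta|\le C$. Then $|u(q,t)-\int u(t)\beta|\le C\delta$. Testing (H) with $\beta$ gives $|\frac d{dt}\int u\beta|\le C\delta$. These two bounds imply the last claim.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{2-thm}]
If $q\ne p_*$, then \eqref{grad-eq} shows that Lemma \ref{reg-lem} applies for small $r$. Hence $u$ extends smoothly to $(M\setminus\{p_*\})\times\{T\}$.

Fix a large number $N$. For small $x\ne0$, define $t=t(x)$ close to $T$ by
\[
 |x|=N\sqrt{(T-t)s},\qquad s=-\log(T-t).
\]
Then $s=2|\log|x||(1+o(1))$ as $x\to0$. Put $q=\exp_{p_*}(\iota_*x)$ and $r=\sqrt{T-t}$. On $B(q,2r)$, the distance to $p_*$ is at least $|x|/2$. The function $t'\mapsto(T-t')|\log(T-t')|$ decreases near $T$. By \eqref{grad-eq}, Lemma \ref{reg-lem} therefore applies with $\delta=C(N^{-1}+s^{-1/20})$. It gives
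\[
 |u_*(x,T)-u_*(x,t)|\le CN^{-1}+o(1).
\]
Next we use \eqref{main-eq} with $|Y|=N\sqrt s$. It gives
\[
 u_*(x,t)=U(x',\theta)+O(N^3s^{-1/4}),\qquad\theta=(T-t)\Bigl(1-\frac{2k}{\kappa s}\Bigr)+\frac{|x''|^2}{\kappa s}.
\]
Put $\theta_*=|x''|^2/(2\kappa|\log|x||)$. For fixed $N$ and $x\to0$, we have
\[
 |\theta-\theta_*|\le(1+o(1))(T-t),\qquad\min\{\theta,\theta_*\}+|x'|^2\ge\frac{|x|^2}{Cs}=\frac{N^2}C(T-t).
\]
The bound on $\pa_\theta U$ in \eqref{U-eq} then yields $|U(x',\theta)-U(x',\theta_*)|\le CN^{-2}$. This includes the case $\theta_*=0$, in which $U(x',0)$ is defined as a limit. Altogether
\[
 \limsup_{x\to0}|u_*(x,T)-U(x',\theta_*)|\le CN^{-1},
\]
where $C$ does not depend on $N$. Letting $N\to\infty$ proves the theorem.
\end{proof}

\appendix
\section{Appendix}

We prove Lemma \ref{Fan-lem} by the shooting method, which is also the method of \cite{Fan}. Here $\rho=e^{-r^2/4}$, and the equation reads
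\begin{equation}\label{ODE-eq}
 (r^{n-1}\rho f')'=\frac{n-1}2r^{n-3}\rho\sin2f .
\end{equation}

\begin{proof}[\bf Proof of Lemma \ref{Fan-lem}]
The function $f/r$ solves a radial semilinear equation in $\R^{n+2}$ whose coefficients are analytic in $r^2$ and $f/r$. Hence for each $a>0$ there is a unique smooth odd solution $f_a$ with $f_a'(0)=a$. It exists for all $r$ and depends continuously on $a$ in $C^1_{\rm loc}$. Consider the disjoint open sets
\begin{align*}
 \mathcal A&=\{a>0;\ \text{for some $r$, $f_a'>0$ on $[0,r]$ and $f_a(r)>\pi$}\},\\
 \mathcal B&=\{a>0;\ \text{for some $r$, $f_a<\pi$ on $[0,r]$ and $f_a'(r)<0$}\}.
\end{align*}
The function $\mathcal H=r^2(f')^2-(n-1)\sin^2f$ satisfies
\[
 \mathcal H'=\bigl(r^2-2(n-2)\bigr)r(f')^2 .
\]

As $a\to0$, the function $f_a/a$ converges to the regular solution $\varphi$ of $(r^{n-1}\rho\varphi')'=(n-1)r^{n-3}\rho\varphi$ with $\varphi'(0)=1$. Since $r^{n-1}\rho\varphi'$ is positive and increasing, $\varphi$ grows faster than any power. So $r\varphi'>\sqrt{n-1}\,\varphi$ at some point $r_2$ with $r_2^2>2(n-2)$. For small $a$ we then have $f_a'>0$ on $[0,r_2]$ and $\mathcal H(r_2)>0$. It follows that $rf_a'\ge\mathcal H(r_2)^{1/2}$ for $r\ge r_2$. Thus $a\in\mathcal A$.

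As $a\to\infty$, the function $f_a(r/a)$ converges to the regular solution $\bar f$ of \eqref{ODE-eq} with $\rho$ replaced by $1$ and $\bar f'(0)=1$. For $\bar f$, the function $\mathcal H$ decreases strictly from $0$. Hence $0<\bar f<\pi$ for $r>0$, and $\bar f\to\pi/2$. In the variable $\log r$, this equilibrium is a focus, because $(n-2)^2<4(n-1)$. So $\bar f'$ changes sign, and all large $a$ belong to $\mathcal B$.

By connectedness there is $a\notin\mathcal A\cup\mathcal B$. Put $f=f_a$, and suppose that $f'$ has a first zero $r_3$. Then $f(r_3)\le\pi$ since $a\notin\mathcal A$, and $f''(r_3)\le0$. If $\sin2f(r_3)=0$, then $f$ is constant by uniqueness, which is impossible. Hence $f''(r_3)<0$ and $f(r_3)<\pi$, which contradicts $a\notin\mathcal B$. Therefore $f'>0$ and $f<\pi$ everywhere.

The right side of \eqref{ODE-eq} is integrable, so $r^{n-1}\rho f'$ has a limit at infinity. This limit is zero because $f$ is bounded. Thus $\int_0^\infty r^{n-3}\rho\sin2f\,dr=0$, which forces $f(\infty)>\pi/2$. Integrating \eqref{ODE-eq} over $(r,\infty)$ and changing variables, we obtain
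\[
 rf'(r)=-\frac{n-1}{r^2}\int_0^\infty\Bigl(1+\frac{4\sigma}{r^2}\Bigr)^{(n-4)/2}\sin\Bigl(2f\bigl(\sqrt{r^2+4\sigma}\bigr)\Bigr)e^{-\sigma}d\sigma .
\]
This gives $rf'=O(r^{-2})$. Applying $r\pa_r$ repeatedly under the integral sign gives $(r\pa_r)^jf=O(r^{-2})$ by induction on $j$.
\end{proof}

\end{document}
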